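\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\nn}{\mathfrak n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\so}{\mathsf o}
\newcommand{\sg}{\mathsf g}
\newcommand{\sh}{\mathsf h}
\newcommand{\sq}{\mathsf q}
\newcommand{\sts}{\mathsf s}
\newcommand{\lin}{\mathrm{lin}}
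\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cp}{Cap}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.2em}

\title{Cube-root delay and the breakdown of the Bramson correction\\
for Fisher--KPP equations on groups of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Fisher--KPP equations with finitely supported data on an
arbitrary Cayley graph of polynomial growth. We prove that the front
lags only logarithmically behind the linearized equation, as it does on
$\Z^d$, if and only if the group is virtually abelian. On every other
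group, for every generating set and every KPP reaction, there is an open
set of directions in which invasion is slower than the linear prediction
by a constant factor, and in which the Bramson correction is replaced by
a delay of order $t^{1/3}$. We compute the coefficient of $t^{1/3}$, as
an Airy integral along optimal paths, in every regular direction of the
asymptotic cone. On the discrete Heisenberg groups all directions are
regular. The proof combines tilted random walks, a constrained control
problem on a Carnot group, and Ax's transcendence theorem.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G$ be an infinite finitely generated group of polynomial growth,
with identity $e$, and let $S=S^{-1}$ be a finite generating set. This
paper concerns the problem
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
 u_t(t,x)&=\Delta u(t,x)+f(u(t,x)),&&t>0,\quad x\in G,\\
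 u(0,x)&=u_0(x),&&x\in G,
\end{aligned}
\right.
\end{equation}
where $\Delta\phi(x)=\sum_{\sts\in S}(\phi(x\sts)-\phi(x))$. Throughout,
\begin{equation}\label{eq:kpp}
\begin{gathered}
 f\in C^2([0,1]),\quad f(0)=f(1)=0,\quad a:=f'(0)>0,\quad
 0<f(s)\leq as\quad(0<s<1),\\
 0\leq u_0\leq1,\qquad u_0\not\equiv0,\qquad \supp u_0\text{ is finite}.
\end{gathered}
\end{equation}
For $\theta\in(0,1)$, the arrival time at $x$ is
\[
 \cT_\theta(x):=\inf\{t\geq0:u(t,x)\geq\theta\}.
\]
We define $\cT^{\lin}_\theta(x)$ in the same way from the solution
$u^{\lin}=\ee^{t(\Delta+a)}u_0$ of the linearized equation.

Two principles govern KPP fronts in Euclidean space. The speed is that
of the linearized equation, and the nonlinearity contributes only a
logarithmic delay. The delay was found by Bramson \cite{Bramson} on $\R$
and by G\"artner \cite{Gartner} on $\R^d$; see also \cite{HNRR,RRR}. It
persists in periodic media \cite{HNRRPeriodic,Shabani} and on $\Z$
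\cite{BFRZ}. For $G=\Z^d$, Y.~Hu \cite{Hu} recently determined the delay
on the coordinate axes, proved convergence to the critical wave there,
and bounded the front from above in all directions. Hu and Wang
\cite{HuWang} treated periodic reactions on $\Z^d$. A logarithmic delay
also appears on regular trees \cite{AMPP} and in hyperbolic space
\cite{GGQ}. It is natural to ask whether the two principles are a
consequence of the homogeneity of the medium.

They can fail in media that vary on the macroscopic scale. Freidlin
\cite{Freidlin} showed that the front may then be slower than the linear
one, because a path contributes only if the population is present along
all of it. When the diffusivity changes with $t/T$ over a time horizon
$T$, Fang and Zeitouni \cite{FZ} discovered a delay of order $T^{1/3}$.
Its coefficient, which involves the first zero of the Airy function, was
computed by Nolen, Roquejoffre and Ryzhik \cite{NRR}, by Maillard and
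Zeitouni \cite{MZ}, and, for general branching random walks on $\R$, by
Mallein \cite{Mallein}. In these works the inhomogeneity is prescribed.

Less is known on noncommutative groups of polynomial growth. Large balls
converge to a ball in a Carnot group \cite{Pansu,Breuillard}, and a
single random walk satisfies a large deviation principle on this scale
\cite{BC,Tanaka}. The closest work to ours is that of B.~Hu, Li and Sun
\cite{HLS} on a discrete-time branching random walk on the Heisenberg
group with its standard generators. They prove a shape theorem in which
the action is constrained on all initial segments of a path. For mean
offspring below $4$, they show that these constraints lower the maximal
central coordinate, and they locate that coordinate at generation $n$ up
to $O(n^{3/2}\sqrt{\log n})$. In units of time this is an error
$O(\sqrt{n\log n})$. The correction term in this regime is not
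identified there.

We show that, among Cayley graphs of polynomial growth, each of the two
principles characterizes the virtually abelian groups, and we find the
term that replaces the logarithm. Some notation is needed.

By Gromov's theorem \cite{Gromov}, $G$ has a torsion-free nilpotent
subgroup $\Gamma$ of finite index. Choose representatives $\so_i$,
$i\in I$, of the cosets $\Gamma x$, one of which is $e$, and write
$\so_i\sts=\sg(i,\sts)\so_{i\sts}$ with $\sg(i,\sts)\in\Gamma$. For
$x=g\so_i$ with $g\in\Gamma$, put $[x]:=g^{-1}$. This is the displacement
from $x$ back to the initial datum. The group $\Gamma$ is a lattice in a
simply connected nilpotent Lie group, which we identify with its Lie
algebra $\nn$. Choose a splitting $\nn=V_1\oplus V_2\oplus\cdots$ such
that $\nn_j:=V_j\oplus V_{j+1}\oplus\cdots$ is the lower central series.
Let $\delta_t$ act on $V_j$ as multiplication by $t^j$. Put $V=V_1$ and
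$k=\dim V$, and let $\pi:\nn\to V$ be the projection. The product
$g*g':=\lim_{t\to\infty}\delta_{1/t}(\delta_tg\cdot\delta_tg')$ makes
$\nn$ a Carnot group, the asymptotic cone of $G$. For a control
$v\in L^1([0,1];V)$, let $\gamma_v$ be the horizontal curve in $(\nn,*)$
that starts at $0$ and has left-invariant velocity $v$. The endpoint map
is $E(v):=\gamma_v(1)$.

For $\lambda\in V^*$, let $H(\lambda)-a$ be the Perron eigenvalue of
\begin{equation}\label{eq:matrix}
 \phi\longmapsto\Bigl(\sum_{\sts\in S}
 \bigl[\ee^{\lambda\cdot\pi\sg(i,\sts)}\phi(i\sts)-\phi(i)\bigr]\Bigr)_{i\in I}
 \qquad(\phi\in\R^I),
\end{equation}
and let $L$ be the Legendre transform of $H$. When $G=\Gamma$, this is
$H(\lambda)=a+\sum_{\sts}(\ee^{\lambda\cdot\pi\sts}-1)$. Set
\begin{equation}\label{eq:K}
\begin{gathered}
 R_v(s):=-\int_0^sL(v(s'))\,\dd s',\qquad
 \cA:=\{v:R_v\geq0\text{ on }[0,1]\},\\
 K:=E(\cA),\qquad K_{\lin}:=E(\{v:R_v(1)\geq0\}).
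\end{gathered}
\end{equation}
Let $N(g):=\min\{t\geq0:g\in\delta_tK\}$, and define $N_{\lin}$ from
$K_{\lin}$ likewise. For $x\in G$ we write $N(x):=N([x])$, which is
comparable to the word length $|x|_S$ for large $x$. The direction of $x$
is $\hat x:=\delta_{1/N(x)}[x]\in\partial K$. To leading order,
$\cT_\theta\sim N$ and $\cT_\theta^{\lin}\sim N_{\lin}$; see
Proposition~\ref{prop:shape}, which is the analogue for \eqref{eq:main}
of the shape theorem in \cite{HLS}.

\begin{theorem}\label{thm:dichotomy}
Assume \eqref{eq:kpp}, and let $\theta\in(0,1)$.
\begin{enumerate}
\item If $G$ is virtually abelian, there is $C>0$ such that, for all
$x\in G$,
\[
 N(x)-C\leq\cT^{\lin}_\theta(x)\leq\cT_\theta(x)\leq N(x)+C\log(2+|x|_S).
\]
\item If $G$ is not virtually abelian, there are a nonempty open set
$U\subset\partial K$, on which $N_{\lin}<1$, and a continuous function
$\Theta:U\to(0,\infty)$ such that
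\begin{equation}\label{eq:dichotomy}
\begin{aligned}
 \cT_\theta(x)&=N(x)+\bigl(\Theta(\hat x)+o(1)\bigr)N(x)^{1/3},\\
 \cT^{\lin}_\theta(x)&=\bigl(N_{\lin}(\hat x)+o(1)\bigr)N(x)
\end{aligned}
\end{equation}
as $|x|_S\to\infty$ with $\hat x$ in a compact subset of $U$.
\end{enumerate}
\end{theorem}

Thus each of the relations
\[
 \cT_\theta-\cT^{\lin}_\theta=O(\log|x|_S),\qquad
 \cT_\theta/\cT_\theta^{\lin}\to1,\qquad
 \cT_\theta=N+o(N^{1/3})
\]
holds if and only if $G$ is virtually abelian. There are no exceptional
choices of $S$ or $f$. Part (i) is the expected counterpart of the
Euclidean results and is included to complete the classification.

We now describe the coefficient of $N^{1/3}$. A control $v\in\cA$ is
\emph{optimal} for $g\in\partial K$ if $E(v)=g$. It is \emph{regular} if
$\dd E_v$ is onto. A direction $g\in\partial K$ is \emph{regular} if all
its optimal controls are regular. Let $v$ be a regular optimal control.
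Lemma~\ref{lem:structure} shows that $\lambda(s):=\nabla L(v(s))$ is
Lipschitz and that $H(\lambda(s))$ is nondecreasing. Put
$\sigma^2:=D^2H(\lambda)[\lambda,\lambda]$ and
\begin{equation}\label{eq:Theta}
 \Theta(v):=\frac{\alpha_1}{2^{1/3}}\int_0^1
 \frac{\bigl(\sigma(s)\,\frac{\dd}{\dd s}H(\lambda(s))\bigr)^{2/3}}
      {H(\lambda(s))^{5/3}}\,\dd s,
\end{equation}
where $-\alpha_1=-2.338\ldots$ is the largest zero of the Airy function.
For a regular direction $g$, let $\Theta_-(g)$ and $\Theta_+(g)$ be the
minimum and the maximum of $\Theta(v)$ over its optimal controls.

\begin{theorem}\label{thm:expansion}
Assume \eqref{eq:kpp}. Let $\theta\in(0,1)$, and let $g\in\partial K$ be
regular. If $t_n\to\infty$ and $\delta_{1/t_n}[x_n]=g+o(t_n^{-2/3})$, then
\begin{equation}\label{eq:ray}
 \cT_\theta(x_n)=t_n+\Theta_-(g)\,t_n^{1/3}+o(t_n^{1/3}).
\end{equation}
For every sequence with $|x_n|_S\to\infty$ and $\hat x_n\to g$,
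\begin{equation}\label{eq:cone}
 \Theta_-(g)-o(1)\leq\frac{\cT_\theta(x_n)-N(x_n)}{N(x_n)^{1/3}}
 \leq\Theta_+(g)+o(1).
\end{equation}
\end{theorem}

Sequences as in \eqref{eq:ray} exist for every $g$: take $[x_n]$ at
bounded distance from $\delta_{t_n}g$. No uniqueness of the optimal
control and no second-order condition are assumed. The regular directions
form an open set, which is never empty. If $(\nn,*)$ has step at most
two, almost every point of $\nn$ has a regular direction, because the
critical values of $E$ lie in a proper algebraic subvariety
\cite{LMOPV}. If $(\nn,*)$ is a Heisenberg group, every nonzero control
is regular \cite[Section~2.1]{LMOPV}. Theorem~\ref{thm:expansion} then
covers \emph{every} direction, for every generating set. In particular,
it gives the second term for the continuous-time analogue of the central
front of \cite{HLS}.

\begin{corollary}\label{cor:heisenberg}
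Let $G=\Z^3$ with the product
$(x_1,x_2,x_3)(y_1,y_2,y_3)=(x_1+y_1,x_2+y_2,x_3+y_3+x_1y_2)$, and let
$S=\{(\pm1,0,0),(0,\pm1,0)\}$. Under \eqref{eq:kpp}, there are
$c_1,c_2>0$, depending only on $a$, such that for each $\theta\in(0,1)$
\[
 \max\{x_3:u(t,x)\geq\theta\}=c_1t^2-(c_2+o(1))\,t^{4/3}
 \qquad(t\to\infty).
\]
\end{corollary}

The mechanism is as follows. To build up the noncommutative coordinates,
an optimal path must turn. The Laplacian is anisotropic, so a turning
path sees a dispersion relation that varies on the macroscopic scale,
although the graph is homogeneous. Formula \eqref{eq:Theta} is Mallein's
Airy integral for this effective environment. His treatment of the
linear variational problem and his decomposition into time blocks of
length $T^{2/3}$ are used below. Three further difficulties arise here.
First, the environment is selected by the path, and $E$ is nonlinear.
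For the upper bound on $u$, we split the trajectories into polynomially
many classes and construct a separate barrier for each class from a
penalized control problem. Second, for the lower bound a trajectory must
hit one prescribed vertex, while a discrepancy of order $T$ in the second
layer would naively cost time $\sqrt T$. We remove it by inserting short
words at many scales. Third, one must exclude an accidental isotropy of
$H$. This follows from Ax's theorem \cite{Ax}, and an argument of Agrachev
\cite{Agrachev} then supplies regular directions.

Sections~\ref{sec:prelim}--\ref{sec:control} contain the tools, and
Section~\ref{sec:leading} treats the leading order.
Sections~\ref{sec:upper} and~\ref{sec:lower} prove
Theorem~\ref{thm:expansion}. Section~\ref{sec:positive} completes the
proofs of Theorem~\ref{thm:dichotomy} and Corollary~\ref{cor:heisenberg}.
Section~\ref{sec:remaining} lists what is left open.

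\section{Preliminaries}\label{sec:prelim}

We fix a Euclidean norm $|\cdot|$ on $\nn$. Constants $C,c>0$ may change
from line to line. Since $\Delta$ is bounded on $\ell^\infty(G)$, problem
\eqref{eq:main} has a unique global solution and obeys the comparison
principle, exactly as in \cite[Lemma~2.1]{Hu}. In particular,
$0<u\leq\min\{1,u^{\lin}\}$ for $t>0$.

We use the following standard facts; see
\cite[Chapter~II]{Raghunathan} and \cite{Guivarch,Breuillard}. The group
$G$ is virtually abelian exactly when $\nn=V$. The map $\pi$ is a
homomorphism. The group $\Gamma\cap\nn_j$ is a cocompact lattice in
$\nn_j$, and it projects onto a lattice in $V_j$. If $g\in\Gamma$ has
components $g_j\in V_j$, then
\begin{equation}\label{eq:box}
 1+|g|_S\asymp1+\max_j|g_j|^{1/j}.
\end{equation}
The product $\delta_{1/T}(\delta_Tg\cdot\delta_Tg')$ is polynomial in
$g,g',1/T$. On bounded sets it equals $g*g'+O(|g||g'|/T)$.

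From now on, brackets and $\Ad$ refer to $(\nn,*)$. The map $E$ is smooth
on $L^1$, satisfies $E(\varrho v)=\delta_\varrho E(v)$, and has
differential \cite[Section~2.1]{LMOPV}
\begin{equation}\label{eq:Lambda}
 \dd E_v(w)=\int_0^1\Lambda_v(s)w(s)\,\dd s,\qquad
 \Lambda_v(s):=\mathsf R_{E(v)}\Ad_{\gamma_v(s)}|_V.
\end{equation}
Here $\mathsf R_g$ is the differential at $0$ of right translation by
$g$. Since $\frac{\dd}{\dd s}\Ad_{\gamma_v}w=\Ad_{\gamma_v}[v,w]$, for
each $\xi\in\nn^*$ we have
\begin{equation}\label{eq:skew}
 (\xi\Lambda_v)'(s)=B_sv(s),\qquad
 B_s:V\to V^*\text{ antisymmetric and continuous in }s.
\end{equation}
Let $v,w$ range over a bounded subset of $L^1$, and put
$y(s)=\int_0^s(w-v)$. Integrating \eqref{eq:Lambda} by parts along the
segment from $v$ to $w$ gives
\begin{equation}\label{eq:E1}
 |E(w)-E(v)|\leq C|y(1)|+C\int_0^1|y|\,(|v|+|w|).
\end{equation}
Apply this to the restrictions of $v,w$ to $[0,s]$. It gives
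$\norm{\Lambda_w-\Lambda_v}_\infty\leq C\norm y_\infty$, and hence
\begin{equation}\label{eq:E2}
 |E(w)-E(v)-\dd E_v(w-v)|\leq C\norm y_\infty\norm{w-v}_{L^1}.
\end{equation}
In particular, if $v_n\to v$ weakly in $L^1$, then $E(v_n)\to E(v)$ and
$\Lambda_{v_n}\to\Lambda_v$ uniformly.

Let $(X_r)_{0\leq r\leq T}$ be the walk with generator $\Delta$ started
at $x$. Denote its law by $\PP$ and its filtration by $\cF_r$. Write
\[
 X_r=[x]^{-1}h_r\so_{i_r},\qquad h_r\in\Gamma,\quad h_0=e.
\]
We use $r\in[0,T]$ for the time of the walk and $s=r/T$ for the rescaled
time. Suppose that a trajectory has at most $CT$ jumps. Replace each jump
of $s\mapsto\pi h_{sT}/T$ by an affine ramp on a very short interval, and
let $v^T$ be the derivative of the resulting path. Then
\begin{equation}\label{eq:discrete}
 \delta_{1/T}h_T=E(v^T)+O(1/T).
\end{equation}
Indeed, all partial products stay bounded after rescaling, by
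\eqref{eq:box}. Each jump introduces an error $O(T^{-2})$ and multiplies
the previous error by $1+O(1/T)$.

Given a bounded control $v$, a constant $C_0$ and an interval
$D\subset[0,T]$ containing $n_D$ jumps, define
\begin{equation}\label{eq:Y}
 Y_r:=\pi h_r-T\int_0^{r/T}v,\qquad
 \omega_D:=\osc_DY+(n_D-C_0|D|)_+.
\end{equation}

\begin{lemma}\label{lem:linearization}
Divide $[0,T]$ into intervals $D$ of equal length $\ell\geq1$, and put
$\cV:=\sum_D\omega_D$. If the trajectory has at most $CT$ jumps, then
\[
 \Bigl|\delta_{1/T}h_T-E(v)-\frac1T\int_0^T\Lambda_v(r/T)\,\dd Y_r\Bigr|
 \leq\frac CT+\frac C{T^2}\bigl(\ell+\norm Y_\infty\bigr)\cV.
\]
\end{lemma}

\begin{proof}
Let $\bar Y$ be the piecewise affine interpolation of $Y$ at the division
points, and set $\bar v(s)=v(s)+\bar Y'(sT)$. By \eqref{eq:E2},
\[
 |E(\bar v)-E(v)-\dd E_v(\bar v-v)|\leq CT^{-2}\norm Y_\infty\cV.
\]
By \eqref{eq:E1},
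$|E(v^T)-E(\bar v)|\leq CT^{-2}\sum_D(1+\osc_DY)(\ell+\omega_D)$, and
$\osc_DY\leq2\norm Y_\infty$. Finally, an integration by parts shows that
replacing $\dd\bar Y$ by $\dd Y$ in
$\dd E_v(\bar v-v)=T^{-1}\int\Lambda_v\,\dd\bar Y$ costs at most
$CT^{-2}\ell\cV$. Now use \eqref{eq:discrete}.
\end{proof}

\begin{lemma}\label{lem:amplification}
For each $\theta\in(0,1)$ there is $C_\theta$ with the following property.
If $u(t_0,x)\geq\eta$ with $\eta\in(0,1]$, then $u(t,x)\geq\theta$ for all
$t\geq t_0+C_\theta(1+\log(1/\eta))$. The same holds for $u^{\lin}$.
\end{lemma}

\begin{proof}
Put $c=\frac12\inf_{0<s\leq\theta}f(s)/s$. Since $G$ is amenable, some
finite set has principal Dirichlet eigenvalue at most $c$. Its
eigenfunction $\phi\geq0$, extended by zero, satisfies
$\Delta\phi\geq-c\phi$. After a left translation, $\phi(x)=\max\phi=1$.
The heat semigroup gives $u(t_0+1,\cdot)\geq c'\eta\phi$, with $c'$
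independent of $x$. The function
$\min\{\theta,c'\eta\ee^{c(t-t_0-1)}\}\phi$ is a subsolution of both the
nonlinear and the linear equation.
\end{proof}

Consequently, $u(T_n,x_n)\to0$ implies $\cT_\theta(x_n)\geq T_n-C$ for
large $n$, and likewise for $u^{\lin}$.

\section{Tilted walk estimates}\label{sec:tilt}

\begin{lemma}\label{lem:tilt}
The function $H$ is even, real analytic and superlinear, $D^2H$ is
positive definite, and $\min H=H(0)=a$. Let $\lambda:[0,1]\to V^*$ be
Lipschitz, let $v=\nabla H(\lambda)$, and put
$M_r:=\int_0^r\lambda(r'/T)\cdot\dd Y_{r'}$. For each $T\geq1$ there is a
law $\QQ$ for the walk with the following properties. The constants,
including $C_0$ in \eqref{eq:Y}, depend on $\lambda$ only through its
supremum and Lipschitz norms.
\begin{enumerate}
\item On $\cF_r$, the density is
$\dd\QQ/\dd\PP=\exp\bigl(ar-TR_v(r/T)+M_r+O(1)\bigr)$.
\item If $D=[r,r+\ell]$ with $\ell\geq1$, then
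$\QQ(\omega_D\geq y\mid\cF_r)\leq C\exp(-cy^2/(\ell+y))$ for $y>0$.
\item Consider a sequence of such tilts, with bounded norms, and of
intervals $[r,r+b\ell]$ with $b$ fixed and $\ell\to\infty$, on which the
tilt converges uniformly to a constant $\lambda_0$. Conditionally on
$\cF_r$, and uniformly in the past,
$(\ell^{-1/2}(Y_{r+t\ell}-Y_r))_{0\leq t\leq b}$ converges in law to a
Brownian motion with covariance $D^2H(\lambda_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix \eqref{eq:matrix} is irreducible, and its transpose
corresponds to $-\lambda$. Hence $H$ is even and analytic, and there is a
positive eigenvector $\phi_\lambda$ depending analytically on $\lambda$.
Every $g\in\Gamma$ is the product of the labels $\sg$ along a closed path
in $I$, of length $n$ say. Thus
$H(\lambda)+|S|\geq\ee^{\lambda\cdot\pi g/n}$, and $H$ is superlinear. Set
\[
 c_\lambda(i,\sts):=\ee^{\lambda\cdot\pi\sg(i,\sts)}
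   \frac{\phi_\lambda(i\sts)}{\phi_\lambda(i)},\qquad
 \chi_\lambda:=\nabla_\lambda\log\phi_\lambda,\qquad
 z_\lambda(i,\sts):=\pi\sg(i,\sts)+\chi_\lambda(i\sts)-\chi_\lambda(i).
\]
The eigenvalue equation reads $\sum_\sts c_\lambda=H(\lambda)-a+|S|$.
Differentiating it twice gives
\begin{equation}\label{eq:moments}
 \sum_\sts c_\lambda z_\lambda=\nabla H(\lambda),\qquad
 \sum_\sts c_\lambda\bigl(z_\lambda^{\otimes2}
  +\nabla\chi_\lambda(i\sts)-\nabla\chi_\lambda(i)\bigr)=D^2H(\lambda).
\end{equation}
Average the second identity against the invariant law of the chain on $I$
with rates $c_\lambda$. It shows that $D^2H\geq0$, and that a null
direction annihilates every $z_\lambda(i,\sts)$. Such a direction
annihilates $\pi\Gamma$, so it is zero.

Under $\QQ$, let the letter $\sts$ be used at rate
$c_{\lambda(r/T)}(i_r,\sts)$. The logarithm of the density is
$\int\lambda\cdot\dd(\pi h)-\int(H(\lambda)-a)$, plus a sum of increments
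of $\log\phi_\lambda$ which telescopes up to $O(1)$. Since
$\lambda\cdot v-H(\lambda)=L(v)$, this is (i). By the first identity in
\eqref{eq:moments}, $Y$ differs by $O(1)$ from a martingale with bounded
jumps and bounded jump rate. Let $C_0$ exceed that rate. Bernstein's
inequality for martingales gives (ii). By the second identity, the
predictable bracket of this martingale is $\int D^2H(\lambda)\,\dd r$, up
to $O(1)$ and another such martingale. Thus (iii) follows from the
martingale central limit theorem \cite[Theorem~7.1.4]{EK}.
\end{proof}

It follows that $L$ is finite, analytic and superlinear, with $D^2L>0$
and $\min L=L(0)=-a$. For $\sigma>0$ and $\kappa\geq0$, put
\[
 \cE(\sigma,\kappa):=2^{-1/3}\alpha_1(\sigma\kappa)^{2/3}.
\]
When $\kappa>0$, this is the lowest Dirichlet eigenvalue of
$-\frac12\sigma^2\partial_y^2+\kappa y$ on $(0,\infty)$. The normalized
eigenfunction $\psi$ satisfies
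$\int y\psi^2=\partial_\kappa\cE=2\cE/(3\kappa)$.

\begin{lemma}\label{lem:brownian}
Let $\lambda\neq0$, $\kappa>0$, $\Sigma=D^2H(\lambda)$,
$\sigma^2=\Sigma[\lambda,\lambda]$ and $\cE=\cE(\sigma,\kappa)$. The
constants $C$ below are locally uniform in $(\lambda,\kappa)$.
\begin{enumerate}
\item If $\mathsf B$ is a real Brownian motion with variance $\sigma^2$,
then for $b\geq1$
\[
 \sup_{y\geq0}\EE_y\Bigl[\ee^{-\kappa\int_0^b\mathsf B};\
 \mathsf B\geq0\text{ on }[0,b]\Bigr]\leq C\ee^{-\cE b}.
\]
\item Let $W$ be a Brownian motion in $V$ with covariance $\Sigma$, and
put $z:=-\frac{2\cE}{3\kappa\sigma^2}\Sigma\lambda$. For every $\eta>0$
there are $b,b'>0$ such that, from every starting point $|W_0|\leq\eta$,
the event
\[
 \sup_{[0,b]}|W|<b',\qquad \sup_{[0,b]}\lambda\cdot W<C\eta,\qquad
 |W_b|<\eta,\qquad\Bigl|\frac1b\int_0^bW-z\Bigr|<C\eta
\]
has probability greater than $\exp(-b(\cE/3+\eta))$.
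\end{enumerate}
\end{lemma}

\begin{proof}
At time $1/2$, the Feynman--Kac semigroup in (i) maps the constant $1$
into $L^2$, and it maps $L^2$ into $L^\infty$. At time $b-1$ its norm on
$L^2$ is $\ee^{-\cE(b-1)}$. This proves (i).

For (ii), write $W=\sigma^{-2}(\lambda\cdot W)\Sigma\lambda+W^\perp$.
Then $W^\perp$ is a Brownian motion in $\ker\lambda$, independent of
$\mathsf B:=2\eta|\lambda|-\lambda\cdot W$. Choose a large centered ball
in $\ker\lambda$ with Dirichlet ground state $\psi^\perp$ and eigenvalue
$\epsilon<\eta/3$. The Doob transform of $(\mathsf B,W^\perp)$ by
$\psi\psi^\perp$ is an ergodic diffusion with $\mathsf B>0$. Its
stationary mean is $(2\cE/(3\kappa),0)$. Consider the event in (ii),
together with the condition
$\kappa\int_0^b\mathsf B>b(2\cE-\eta)/3$. For large $b$ and suitable
$b'=b'(b)$, it has transformed probability at least $c_\eta>0$, with
$c_\eta$ independent of $b$ and of the starting point. On this event, the
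density of the original law with respect to the transformed one is at
least
\[
 c_\eta'\exp\Bigl(-(\cE+\epsilon)b+\kappa\int_0^b\mathsf B\Bigr)
 \geq c_\eta'\ee^{-b(\cE+2\eta)/3}.
\]
Take $b$ large.
\end{proof}

The next two lemmas connect the walk with \eqref{eq:main}. They are the
first and second moment methods, written in terms of capacity and flows
in the spirit of Lyons \cite{Lyons}. For $\mathcal B\in\cF_T$, set
\[
 \Cp(\mathcal B):=\inf\bigl\{\EE[\ee^{a\varsigma};\varsigma\leq T]:
 \varsigma\text{ is a stopping time with }\varsigma\leq T
 \text{ on }\mathcal B\bigr\}.
\]

\begin{lemma}\label{lem:capacity}
The set function $\Cp$ is subadditive, and
$u(T,x)\leq\Cp(\{X_T\in\supp u_0\})$. For every stopping time $\varsigma$,
\begin{equation}\label{eq:capacity}
 \Cp(\mathcal B)\leq\EE[\ee^{a\varsigma};\varsigma\leq T]
 +\ee^{aT}\PP(\mathcal B,\ \varsigma>T).
\end{equation}
\end{lemma}

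\begin{proof}
For subadditivity, take the minimum of the stopping times. Since
$f(u)\leq au$, the process $\ee^{ar}u(T-r,X_r)$ is a bounded
submartingale. Stop it at $\varsigma\wedge T$ and use $u\leq1$. For
\eqref{eq:capacity}, stop at time $T$ on
$\mathcal B\cap\{\varsigma>T\}$.
\end{proof}

A trajectory is a sequence of letters of $S$ with their times. A
\emph{repair of size $(n_1,n_2)$} is an insertion of at most $n_1$ words,
of total length at most $n_2$, at times in $(\Z\cap[0,T])\cup\{T\}$, after
which the trajectory ends at $e$.

\begin{lemma}\label{lem:flow}
Let $T\geq2$, $A\geq0$ and $n_2\leq CT$. Suppose that a law $\PP'$
satisfies
\begin{equation}\label{eq:density}
 \frac{\dd\PP'}{\dd\PP}\Big|_{\cF_r}\leq\ee^{ar+A}\qquad(0\leq r\leq T),
\end{equation}
and that $\PP'$-almost every trajectory has a repair of size $(n_1,n_2)$.
Then
\[
 \cT_\theta(x)\leq T+C\bigl(A+n_2+(1+n_1)\log T\bigr).
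\]
If \eqref{eq:density} is assumed only for $r=T$, the same bound holds for
$\cT_\theta^{\lin}(x)$.
\end{lemma}

\begin{proof}
There are at most $\exp(Cn_2+Cn_1\log T)$ possible repairs. Condition
$\PP'$ on the event that the most likely one works. For each of its words,
of length $n$ say, insert a time interval of length $n$ on which the walk
is conditioned to spell that word. Under $\PP$ the letters arrive as
independent Poisson processes, so this has probability
$\ee^{-|S|n}n^n/n!\geq\ee^{-|S|n}$. We obtain a law on $[0,T']$, with
$T'\leq T+n_2$, carried by $\{X_{T'}=e\}$. Its density $D_r$ on $\cF_r$ is
at most $\ee^{ar+A'}$, where $A'=A+Cn_2+Cn_1\log T$.

Run a branching random walk from $x$, with binary branching at rate $a$.
Let $Z$ be the sum of $\ee^{-aT'}D_{T'}$ over the ancestral paths of the
particles alive at time $T'$. The many-to-one and many-to-two formulas
\cite{HR} give $\EE Z=1$ and
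\[
 \EE Z^2=\ee^{-aT'}\EE D_{T'}^2
  +2a\int_0^{T'}\ee^{-ar}\EE D_r^2\,\dd r\leq(1+2aT')\ee^{A'}.
\]
Hence $e$ is occupied at time $T'$ with probability at least
$\ee^{-A'}/(1+2aT')$. Now $f(s)\geq as-Cs^2$ and $u(1,e)>0$. By comparison
and McKean's representation \cite{McKean}, $u(T'+1,x)$ is at least a
constant times this probability. Apply Lemma~\ref{lem:amplification}. In
the linear case use $\ee^{aT'}\PP(X_{T'}=e)\geq\ee^{-A'}$ instead.
\end{proof}

\section{Optimal controls}\label{sec:control}

The set $\cA$ is convex, contains $0$, and is weakly compact in $L^1$
because $L$ is convex and superlinear. So $K$ is compact, and
$\delta_\varrho K\subset K$ for $\varrho\leq1$. By Chow's theorem, $K$ is
a neighborhood of $0$. Concatenation of controls gives
$N(g*g')\leq N(g)+N(g')$. Thus $N$ is continuous and
$\partial K=\{N=1\}$. The same applies to $K_{\lin}$ and $N_{\lin}$. The
regular directions form an open set, by weak compactness.

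We use the multiplier rule in the following form. Let $\Phi$ be a $C^1$
map from a Banach space to $\R^n$, and let $v$ belong to a convex set
$\mathcal K$. If $\Phi(v)$ is not interior to $\Phi(\mathcal K)$, there is
$\xi\neq0$ with
\begin{equation}\label{eq:multiplier}
 \xi\cdot\dd\Phi_v(w-v)\leq0\qquad(w\in\mathcal K).
\end{equation}
Otherwise $\dd\Phi_v(\mathcal K-v)$ contains a simplex around $0$, and
Brouwer's theorem on a small copy of that simplex makes $\Phi(v)$ interior.

Put
\[
 F(\lambda):=\lambda\cdot\nabla H(\lambda)-H(\lambda)=L(\nabla H(\lambda)),
 \qquad\cC:=\{F=0\}.
\]
Since $\nabla F=D^2H(\lambda)\lambda$, the function $F$ increases strictly
from $-a$ to $+\infty$ along each ray. For $p\neq0$, define $m(p)>0$ by
$p/m(p)\in\cC$, and put $m(0)=0$. Then $m$ is homogeneous of degree one,
Lipschitz, and analytic away from $0$. The next lemma is a vector-valued
version of \cite[Proposition~1.1]{Mallein}.

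\begin{lemma}\label{lem:linear}
Let $p\in C([0,1];V^*)$ be nonzero, put $s_0=\sup\{s:p(s)\neq0\}$, and let
$v$ maximize $\int p\cdot w$ over $w\in\cA$. There is a continuous
nonincreasing function $\mu:[0,s_0)\to(0,\max m(p)]$ such that
\[
 v=\nabla H(p/\mu)\ \text{ a.e.\ on }[0,s_0),\qquad
 R_v=0\text{ and }\mu=m(p)\ \text{ on }\supp(\dd\mu)\cap(0,s_0).
\]
If $p$ has no zero, then $\mu\geq\min m(p)$ and $R_v(1)=0$.
\end{lemma}

\begin{proof}
Minimize $\int_0^{s_0}\mu H(p/\mu)$ over nonincreasing $\mu\geq0$. Where
$\mu=0$, the integrand is $+\infty$ if $p\neq0$ and $0$ if $p=0$. Its
derivative in $\mu$ is $-F(p/\mu)$, which has the sign of $\mu-m(p)$. So
we may assume $\min m(p)\leq\mu\leq\max m(p)$. Helly's theorem and Fatou's
lemma give a minimizer, which is positive on $[0,s_0)$. Put
$\bar v=\nabla H(p/\mu)$ on $[0,s_0)$ and $\bar v=0$ afterwards.

The variations $\mu+\epsilon\1_{[0,s]}$ show that $\bar v\in\cA$. Let
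$s(c)=\sup\{s:\mu(s)>c\}$, with $\sup\varnothing=0$. For $c'>0$, the
variation $\mu-\epsilon(\mu-c')_+$ gives
\[
 0\leq\int_0^{s_0}(\mu-c')_+L(\bar v)=-\int_{c'}^\infty R_{\bar v}(s(c))\,\dd c.
\]
Hence $R_{\bar v}(s(c))=0$ for almost every $c>0$. It follows that
$\int\mu L(\bar v)=0$ and that $R_{\bar v}=0$ on
$\supp(\dd\mu)\cap(0,s_0)$. If $\inf\mu>0$, also $R_{\bar v}(s_0)=0$. For
$w\in\cA$ the same formula gives $\int\mu L(w)\leq0$, so
\[
 \int p\cdot w\leq\int\mu H(p/\mu)+\int\mu L(w)
 \leq\int\mu H(p/\mu)=\int p\cdot\bar v.
\]
Equality forces $w=\bar v$ on $[0,s_0)$, so $v=\bar v$ there. At a point
$s\in\supp(\dd\mu)\cap(0,s_0)$, the function $R_v$ has a minimum. Its
one-sided derivatives give $F(p(s)/\mu(s-))\geq0\geq F(p(s)/\mu(s+))$,
that is, $\mu(s-)\leq m(p(s))\leq\mu(s+)$. Thus $\mu$ is continuous and
equals $m(p)$ at $s$.
\end{proof}

In particular, the Lipschitz constant of $\mu$ on any interval is at most
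that of $m(p)$ on $[0,s_0)$. If $p$ is Lipschitz and has no zero, an
integration by parts gives
\begin{equation}\label{eq:slack}
 \mu'R_v=0\ \text{ a.e.},\qquad\int_0^1\mu R_v'=0.
\end{equation}
Write $\mathfrak d(g):=\partial_\varrho\delta_\varrho g|_{\varrho=1}$.

\begin{lemma}\label{lem:structure}
Let $v$ be a regular optimal control for $g$. Then
$\lambda:=\nabla L(v)$ is Lipschitz and has no zero, and
$\mu:=1/H(\lambda)$ is nonincreasing. There is $\xi\in\nn^*$ with
\[
 p:=\xi\Lambda_v=\mu\lambda,\qquad\xi\cdot\mathfrak d(g)=1.
\]
The control $v$ maximizes $\int p\cdot w$ over $\cA$, with $\mu$ as in
Lemma~\ref{lem:linear}. Any other nonzero covector with this maximum
property is a positive multiple of $\xi$. Moreover,
\begin{equation}\label{eq:corank}
 \bigl\{\dd E_v(w):w\in L^\infty,\ \lambda\cdot w=0\text{ a.e.}\bigr\}=\ker\xi.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:multiplier}, there is $\xi\neq0$ such that $v$ maximizes
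$\int p\cdot w$ with $p=\xi\Lambda_v$. Regularity gives $p\not\equiv0$.
Apply Lemma~\ref{lem:linear}. On $[0,s_0)$ the control $v$ is continuous,
so $p$ is $C^1$, $\mu$ is locally Lipschitz, and $\lambda=p/\mu$. By
\eqref{eq:skew},
\[
 (\mu H(\lambda))'=-\mu'F(\lambda)+p'\cdot v=0.
\]
So $\mu H(\lambda)$ is a positive constant, which we normalize to be $1$.
On $\supp(\dd\mu)$ we have $\lambda\in\cC$, hence $\mu\geq1/\max_\cC H$
there. It follows that $\inf\mu>0$. Therefore $|v|\leq C|p|$ and
$|p'|\leq C|p|$ on $[0,s_0)$. So $p$ has no zero on $[0,s_0]$, and
$s_0=1$. By \eqref{eq:slack},
\[
 \xi\cdot\mathfrak d(g)=\xi\cdot\dd E_v(v)=\int\mu\,(H(\lambda)+L(v))=1.
\]

Suppose that $\xi'\Lambda_v=\beta p$ for a scalar function $\beta$. Then
$\beta$ is $C^1$. Differentiate, pair with $v$, and use \eqref{eq:skew} to
get $\beta'\,p\cdot v=0$. Since $\lambda\cdot\nabla H(\lambda)>0$, the
function $\beta$ is constant, and regularity gives $\xi'=\beta\xi$. This
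proves the uniqueness of $\xi$. It also shows that the annihilator of the
left-hand side of \eqref{eq:corank} is $\R\xi$.
\end{proof}

With $\kappa:=-\mu'/\mu$, definition \eqref{eq:Theta} becomes
\begin{equation}\label{eq:Theta2}
 \Theta(v)=\int_0^1\mu\,\cE(\sigma,\kappa)\,\dd s.
\end{equation}

\begin{lemma}\label{lem:stability}
Let $v,\xi,p,\mu,\lambda$ be as in Lemma~\ref{lem:structure}. Suppose that
$v_n\to v$ weakly in $L^1$ and that $v_n$ maximizes $\int p_n\cdot w$ over
$\cA$, where
\[
 p_n=\xi_n\Lambda_{v_n}+\tilde p_n,\qquad|\xi_n|=|\xi|,\qquad
 \tilde p_n\to0\text{ in }C^1.
\]
Let $\mu_n$ be given by Lemma~\ref{lem:linear}, and put
$\lambda_n=p_n/\mu_n$.
\begin{enumerate}
\item We have $\xi_n\to\xi$, $p_n\to p$ in $C^1$, and
$(\mu_n,\lambda_n,v_n)\to(\mu,\lambda,v)$ uniformly. For large $n$, the
Lipschitz norms of $\mu_n,\lambda_n$ are bounded in terms of $\min|p|$ and
$\norm p_{C^1}$.
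\item There is an open set $O\subset(0,1)$, depending only on $v$, such
that $\kappa$ is continuous and positive on $O$ and vanishes a.e.\ outside
$O$. On each compact subset of $O$, $R_{v_n}=0$ for large $n$, and
$\mu_n'\to\mu'$ uniformly.
\item We have $\mu_n'\to\mu'$ and $\lambda_n'\to\lambda'$ in $L^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every limit of $\xi_n$ has the maximum property for $v$, so $\xi_n\to\xi$.
Then $p_n\to p$ uniformly, and $p_n$ has no zero for large $n$. By
Lemma~\ref{lem:linear}, $\mu_n$ is bounded above and below, so $v_n$ is
bounded. Hence $p_n$ and $\mu_n$ are uniformly Lipschitz. A uniform limit
$\bar\mu$ of $\mu_n$ satisfies $v=\nabla H(p/\bar\mu)$, so $\bar\mu=\mu$.
Thus $v_n\to v$ uniformly, and \eqref{eq:skew} gives $p_n'\to p'$. This
proves (i).

Put $\beta=-(m(p))'$, and let $O$ be the interior of
$O_0:=\{s\in(0,1):R_v(s)=0,\ \beta(s)>0\}$. Where $R_{v_n}>0$, the
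function $\mu_n$ is locally constant, so
\[
 R_{v_n}''=q_n:=-\nabla F(\lambda_n)\cdot p_n'/\mu_n.
\]
The same holds for $v$, with a continuous function $q$, and $q_n\to q$
uniformly. At an interior zero of $R_v$ we have $F(\lambda)=0$, that is,
$\mu=m(p)$. Differentiating $F(p/m(p))=0$ then gives
$q=\sigma^2\beta/\mu$ at that point. Near a point of $O_0$, therefore,
$R_v$ has no positive local maximum, and its zero set is an interval. So
$O_0\setminus O$ is countable. Almost every point with $\mu'<0$ belongs
to $O_0$, and $\mu'=-\beta$ on $O$.

On a fixed neighborhood of a compact subset of $O$ we have $q_n\geq c>0$.
Suppose that $R_{v_n}>0$ at a point of the compact set. Move from that
point in a direction in which $R_{v_n}$ does not decrease. Then $R_{v_n}$
stays positive and grows at least quadratically. For large $n$ this
contradicts the uniform convergence $R_{v_n}\to R_v=0$. Hence
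$R_{v_n}=0$ and $\mu_n=m(p_n)$ on compact subsets of $O$, which proves
(ii). Finally, $\int|\mu_n'|=\mu_n(0)-\mu_n(1)\to\int|\mu'|$. Together
with (ii), this gives (iii).
\end{proof}

The lemma applies, with $\tilde p_n=0$, whenever the $v_n$ are optimal
controls. It shows that $\Theta$ is weakly continuous on the set of
regular optimal controls. If $g$ is regular, $\Theta_\pm(g)$ are therefore
attained, and $|\xi|$, $1/\min|p|$ and $\norm p_{C^1}$ are bounded
uniformly over the optimal controls for $g$.

\section{The leading order}\label{sec:leading}

Fix a sequence $\lambda^1,\lambda^2,\ldots$ of smooth functions that is
dense in $C([0,1];V^*)$. Let $c_j\geq0$ bound the term $O(1)$ in
Lemma~\ref{lem:tilt}(i) for $\lambda^j$. Choose $j(T)\to\infty$ so slowly
that $\sum_{j\leq j(T)}\ee^{c_j}\leq T$. Call a trajectory on $[0,T]$
\emph{good} if it satisfies the following two conditions.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=3em]
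\item For $0\leq j\leq\log T$, each dyadic subinterval of $[0,T]$ of
length $2^{-j}T$ contains at most $C_1T/(j+1)$ jumps.
\item For $j\leq j(T)$ and $r\leq T$,
$\int_0^r\lambda^j(r'/T)\cdot\dd(\pi h_{r'})
 -\int_0^rH(\lambda^j(r'/T))\,\dd r'<\sqrt T$.
\end{enumerate}

\begin{lemma}\label{lem:good}
For a suitable $C_1$, the trajectories that are not good have capacity
$o(1)$ as $T\to\infty$, uniformly in $x$. Every sequence of good
trajectories with $T\to\infty$ has a subsequence along which
$\pi h_{sT}/T\to\int_0^sv$ uniformly and $\delta_{1/T}h_T\to E(v)$, for
some $v\in\cA$.
\end{lemma}

\begin{proof}
The Poisson Chernoff bound with parameter $(j+1)\log2$ shows that a given
interval violates (G1) with probability at most
$\exp(2|S|T-C_1T\log2)$. For large $C_1$, the failure of (G1) therefore
has probability at most $\ee^{-(a+1)T}$. Let $\varsigma$ be the first time
at which (G2) fails for a given $j$. Lemma~\ref{lem:tilt}(i) gives
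$\EE[\ee^{a\varsigma};\varsigma\leq T]\leq\ee^{c_j-\sqrt T}$. The total
capacity is at most $\ee^{-T}+T\ee^{-\sqrt T}$.

By (G1), the rescaled paths have bounded variation and are asymptotically
equicontinuous. By (G2), a uniform limit $y$ satisfies
$\int_0^s\lambda\cdot\dd y\leq\int_0^sH(\lambda)$ for every $s$ and every
continuous $\lambda$. This extends to bounded Borel $\lambda$. Hence $y$
is absolutely continuous and $\int_0^sL(y')\leq0$. Conclude with
\eqref{eq:E1} and \eqref{eq:discrete}.
\end{proof}

\begin{proposition}\label{prop:shape}
As $|x|_S\to\infty$, we have $\cT_\theta(x)/N(x)\to1$ and
$\cT^{\lin}_\theta(x)/N_{\lin}([x])\to1$.
\end{proposition}

\begin{proof}
Take $T=(1-\epsilon)N(x)$. If $X_T\in\supp u_0$, then
$\delta_{1/T}h_T=\delta_{1/T}[x]+O(1/T)$, which stays away from $K$. By
Lemma~\ref{lem:good}, no good trajectory does this when $x$ is large. So
$u(T,x)\to0$ by Lemma~\ref{lem:capacity}.

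Conversely, take $T=N(x)$ along a sequence with $\hat x\to E(v)$,
$v\in\cA$. Extend $v$ by zero to negative times, and convolve it with a
smooth probability density supported in $[0,\epsilon]$. By Jensen's
inequality, the result $v_\epsilon$ belongs to $\cA$. Tilt by
$\nabla L(v_\epsilon)$, and let $\PP'$ be $\QQ$ conditioned on having at
most $CT$ jumps and $\norm Y_\infty\leq T^{2/3}$. This event has
probability tending to one. Then \eqref{eq:density} holds with $A=o(T)$,
and $\delta_{1/T}h_T\to E(v_\epsilon)$. By \eqref{eq:box}, there is a
repair of size $(1,\epsilon'T)$, where $\epsilon'\to0$ as $\epsilon\to0$.
Lemma~\ref{lem:flow} gives $\cT_\theta(x)\leq(1+C\epsilon'+o(1))T$.

For the linear equation, use $u^{\lin}(T,x)\leq\ee^{aT}\PP(X_T\in\supp u_0)$,
and impose (G2) and \eqref{eq:density} only at $r=T$. The same arguments
apply, since $R_{v_\epsilon}(1)\geq R_v(1)-o(1)$ as $\epsilon\to0$.
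\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}\textup{(i)}]
Here $\nn=V$ and $K=K_{\lin}=\{L\leq0\}$. Let $x$ be large, and put
$T=N(x)$, $v=[x]/T$ and $\lambda=\nabla L(v)\in\cC$. Then
$\lambda\cdot[x]=TH(\lambda)$, and Lemma~\ref{lem:tilt}(i) gives
$u^{\lin}(t,x)\leq C\ee^{(t-T)H(\lambda)}$. Hence
$\cT_\theta^{\lin}(x)\geq T-C$.

Tilt by the constant $\lambda$. Let $\nu$ be the unit vector with
$\lambda\cdot\nu=|\lambda|$, and put $d(r)=\min\{r,T-r\}^{1/2}$. Choose
$\ell_0=2^{-j_0}T$ between a large constant and twice that constant.
Divide $[\ell_0,T-\ell_0]$ at the points $2^{-j}T$ and $T-2^{-j}T$. We
require $|Y_r|<2\sqrt{\ell_0}$ on $[0,\ell_0]$ and
$|Y_r+d(r)\nu|<d(r)/2$ on $[\ell_0,T-\ell_0]$. At the division points we
require $|Y_r+d(r)\nu|<d(r)/4$. By Lemma~\ref{lem:tilt}(iii), each of the
$O(\log T)$ pieces has conditional probability at least $c$. The whole
event thus has probability at least $T^{-C}$. On it, $M_r\leq C$ and
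$|X_{T-\ell_0}|_S\leq C$. Condition $\QQ$ on this event, and apply
Lemma~\ref{lem:flow} on $[0,T-\ell_0]$ with $A=C\log T$.
\end{proof}

\section{The upper bound}\label{sec:upper}

In this section and the next, $g$ is a regular direction,
$g_n\in\partial K$ converges to $g$, $T=T_n\to\infty$, and
\begin{equation}\label{eq:target}
 \delta_{1/T}[x_n]=\delta_{1-\tau T^{-2/3}}\,g_n+o(T^{-2/3})
\end{equation}
for a fixed $\tau\in\R$.

\begin{proposition}\label{prop:upper}
If $\tau<\Theta_-(g)$, then $u(T_n,x_n)\to0$.
\end{proposition}

\begin{proof}
Put $\epsilon=(\Theta_-(g)-\tau)/3$. The proof uses a small number $\eta$
and a large power $J$ of two, both fixed in Step~4. The constants $C,c$
are independent of $\eta$ and $J$, and are uniform over the optimal
controls for $g$. All estimates hold for sufficiently large $n$.

\smallskip\noindent\emph{Step 1: classes of trajectories.}
Let $\chi_1,\ldots,\chi_J$ be smooth probability densities supported in
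the $J$ consecutive subintervals of $[0,1]$ of length $1/J$. For a path
$y$, put $\Pi y=(\int\chi_jy)_{j\leq J}\in V^J$. For a control $v$, let
$\Pi v$ be $\Pi$ of its primitive. Partition $V^J$ into cubes of diameter
$1/T$. Sort the good trajectories ending in $\supp u_0$ according to the
cube that contains $\Pi(\pi h_{\cdot T}/T)$. The number of nonempty
classes is bounded by a power of $T$. By Lemmas~\ref{lem:capacity}
and~\ref{lem:good}, it suffices to prove that each class has capacity at
most $\exp(-T^{1/4})$ for large $n$. If this fails, choose offending
classes $\mathcal B_n$, with cube centers $y_n$. We obtain a contradiction
along a subsequence. By Lemma~\ref{lem:good}, we may assume
$y_n\to\Pi v^*$, where $v^*$ is optimal for $g$.

\smallskip\noindent\emph{Step 2: a reference path for the class.}
Let $(v_n,\varrho_n)$ maximize
\begin{equation}\label{eq:penalized}
 \varrho-J|\Pi v-y_n|^2\qquad\text{subject to}\quad
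 v\in\cA,\quad\tfrac12\leq\varrho\leq2,\quad E(v)=\delta_\varrho g_n.
\end{equation}
Since $g_n\in\partial K$, we have $\varrho_n\leq1$. Fix $\varrho<1$. The
control $\varrho v^*$ is bounded and regular, and
$L(\varrho v^*)\leq\varrho L(v^*)-(1-\varrho)a$. A perturbation of it that
tends to zero in $L^\infty$ therefore remains in $\cA$ and has endpoint
$\delta_\varrho g_n$. Letting $\varrho\uparrow1$ shows that the maximum in
\eqref{eq:penalized} tends to $1$. Thus $\varrho_n\to1$ and
$d_n:=\Pi v_n-y_n\to0$. Along a subsequence, $v_n$ converges weakly to an
optimal control $v$ for $g$. Use the notation of
Lemma~\ref{lem:structure} for $v$.

Apply \eqref{eq:multiplier} to
$(v,\varrho)\mapsto(\varrho-J|\Pi v-y_n|^2,\ E(v)-\delta_\varrho g_n)$. We
obtain $(\nu_n,\xi_n)\neq0$ such that
$\nu_n=\xi_n\cdot\partial_\varrho\delta_\varrho g_n|_{\varrho=\varrho_n}$,
and such that $v_n$ maximizes $\int p_n\cdot w$ over $\cA$, where
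\[
 p_n=\xi_n\Lambda_{v_n}+\tilde p_n,\qquad
 \tilde p_n(s)=-2\nu_nJ\sum_jd_{n,j}\int_s^1\chi_j.
\]
In particular $\xi_n\neq0$, and we normalize $|\xi_n|=|\xi|$. Then
$\tilde p_n\to0$ in $C^1$, so Lemma~\ref{lem:stability} applies, and
$\nu_n\to\xi\cdot\mathfrak d(g)=1$.

Let $\QQ,Y,M$ correspond to the tilt $\lambda_n$. Define $\cV$ as in
Lemma~\ref{lem:linearization}, with $\eta T^{2/3}\leq\ell\leq2\eta T^{2/3}$.
Let $\Omega$ be the largest oscillation of $Y$ on the $J$ consecutive
intervals of length $T/J$. Write $\Pi Y$ for $\Pi(Y_{\cdot T})$. Then
$\norm Y_\infty\leq\Omega+|\Pi Y|$. On $\mathcal B_n$, \eqref{eq:target}
and $\varrho_n\leq1$ give
\[
 \xi_n\cdot\bigl(\delta_{1/T}h_T-E(v_n)\bigr)
 =(1+o(1))\bigl(1-\varrho_n-\tau T^{-2/3}\bigr)+o(T^{-2/3})
 \geq-(\tau+o(1))T^{-2/3}.
\]
Also $\Pi Y=-Td_n+O(1)$ on $\mathcal B_n$, so
\[
 \int_0^T\tilde p_n\cdot\dd Y=-2\nu_nJ\,d_n\cdot\Pi Y
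 \geq J|\Pi Y|^2/T-o(1).
\]
Combine these bounds with Lemma~\ref{lem:linearization}. The term
$C|\Pi Y|\cV/T$ in that lemma is absorbed by $J|\Pi Y|^2/T$, at the cost
of $C\cV^2/(JT)$. Hence, on $\mathcal B_n$,
\begin{equation}\label{eq:reach}
 \int_0^Tp_n\cdot\dd Y\geq-(\tau+o(1))T^{1/3}-\mathcal R,\qquad
 \mathcal R:=\frac CT\Bigl(\ell\cV+\Omega\cV+\frac{\cV^2}J\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: the barrier.}
By \eqref{eq:Theta2} and Lemma~\ref{lem:stability}(ii), there are a finite
union $O'\subset O$ of compact intervals and $\epsilon'\in(0,1)$ such that
\[
 \vartheta:=(1-\epsilon')\,\cE(\sigma,\kappa)\1_{O'}
 \qquad\text{satisfies}\qquad\int_0^1\mu\vartheta\geq\tau+2\epsilon.
\]
Below, functions on $[0,1]$ are evaluated at the rescaled time. Put
$\rho_r:=TR_{v_n}-M_r$, so that
$\ee^{ar}\,\dd\PP/\dd\QQ\leq C\ee^{\rho_r}$ on $\cF_r$. Define $Z_r$ by
\begin{equation}\label{eq:Z}
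 \mu_n(r/T)Z_r:=\frac\epsilon2T^{1/3}+\int_0^r\mu_n\,\dd\rho
 -T^{-2/3}\int_0^r\mu_n\vartheta\,\dd r'.
\end{equation}
With $\kappa_n=-\mu_n'/\mu_n\geq0$, this is equivalent to
\begin{equation}\label{eq:rho}
 \rho_r=Z_r-Z_0+\log\mathcal G_r,\qquad
 \mathcal G_r:=\exp\int_0^r\bigl(T^{-2/3}\vartheta-T^{-1}\kappa_nZ_{r'}\bigr)\dd r',
\end{equation}
where $Z_0\geq cT^{1/3}$. Let $\varsigma$ be the first time at which
$Z\leq0$.

Tile $TO'$ by blocks of length $(b+o(1))T^{2/3}$. We claim that, if $b$
is large, every block $[r,r']$ satisfies
\begin{equation}\label{eq:block}
 \EE_\QQ\bigl[\mathcal G_{r'}\1_{\{\varsigma>r'\}}\mid\cF_r\bigr]
 \leq\mathcal G_r\1_{\{\varsigma>r\}}
\end{equation}
for large $n$. It is enough to consider a sequence of blocks and of pasts
with $r/T\to s\in O'$ and $T^{-1/3}Z_r\to y\in[0,\infty]$. On the block,
$R_{v_n}=0$, so
\[
 \dd Z=-\dd M+(T^{-1}\kappa_nZ-T^{-2/3}\vartheta)\,\dd r,
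\]
and $\kappa_n\to\kappa(s)>0$ uniformly. If $y<\infty$,
Lemma~\ref{lem:tilt}(iii) shows that $T^{-1/3}Z$, in time units $T^{2/3}$,
converges to a Brownian motion with variance $\sigma(s)^2$ started at $y$.
By Lemma~\ref{lem:brownian}(i), the upper limit of the conditional
expectation of $\mathcal G_{r'}\1_{\{\varsigma>r'\}}/\mathcal G_r$ is at
most $C'\exp(-\epsilon'b\,\cE(\sigma(s),\kappa(s)))$. This is less than
$1/2$ for large $b$, uniformly in $s\in O'$. If $y=\infty$, the limit is
zero. This proves \eqref{eq:block}.

Before $\varsigma$, the process $\mathcal G$ is nonincreasing outside
$TO'$, and it grows by at most a bounded factor within each block. Sum
over the $O(T^{1/3})$ blocks and complementary intervals that may contain
$\varsigma$. Since $Z_\varsigma\leq0$, we obtain
\begin{equation}\label{eq:stopped}
 \EE[\ee^{a\varsigma};\varsigma\leq T]
 \leq C\ee^{-Z_0}\EE_\QQ[\mathcal G_\varsigma;\varsigma\leq T]
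 \leq\ee^{-cT^{1/3}}.
\end{equation}

\smallskip\noindent\emph{Step 4: trajectories that avoid the barrier.}
By \eqref{eq:slack}, $\int_0^T\mu_n\,\dd\rho=-\int_0^Tp_n\cdot\dd Y$. On
$\mathcal B_n\cap\{\varsigma>T\}$, \eqref{eq:reach} and \eqref{eq:Z}
therefore give
\[
 0<\mu_n(1)Z_T\leq\mathcal R-\epsilon T^{1/3}.
\]
So $\mathcal R\geq\epsilon T^{1/3}$ on this event, and \eqref{eq:rho}
gives $\rho_T\leq C\mathcal R+CT^{1/3}$. Hence there is a constant $A$,
independent of $\eta$ and $J$, such that
\begin{equation}\label{eq:unstopped}
 \ee^{aT}\PP(\mathcal B_n,\ \varsigma>T)
 \leq C\ee^{-2T^{1/3}}\EE_\QQ[\ee^{A\mathcal R};\mathcal B_n].
\end{equation}
On good trajectories, $\cV\leq CT$ and $\Omega\leq\omega T$, where
$\omega:=C/\log J\geq1/J$. Lemma~\ref{lem:tilt}(ii) shows that the
conditional expectation of $\ee^{t\omega_D}$ is at most $C\ee^{Ct^2\ell}$
for $0\leq t\leq c$. Multiplying over the intervals gives
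$\QQ(\cV\geq y)\leq\exp(CT/\ell-cy^2/T)$ for $y\leq CT$. Likewise,
$\QQ(\Omega\geq y)\leq CJ\exp(-cy^2/(\omega T))$ for $y\leq\omega T$.
Put $\mathcal N:=\cV^2/T+\Omega^2/(\omega T)$. The Cauchy--Schwarz
inequality yields
\[
 \EE_\QQ[\ee^{c\mathcal N};\mathcal B_n]\leq CJ\ee^{CT^{1/3}/\eta}.
\]
Given $\eta$, choose $J$ so large that
$A\cdot CT^{-1}(\Omega\cV+\cV^2/J)\leq\eta^{3/2}\mathcal N$. This is
possible because $\Omega\cV/T\leq\sqrt\omega\,\mathcal N$. Young's
inequality for the remaining term of $\mathcal R$ gives
\[
 A\mathcal R\leq2\eta^{3/2}\mathcal N+CA^2\eta^{1/2}T^{1/3}.
\]
By Jensen's inequality, for small $\eta$,
\[
 \EE_\QQ[\ee^{A\mathcal R};\mathcal B_n]
 \leq CJ\exp\bigl(C(1+A^2)\eta^{1/2}T^{1/3}\bigr).
\]
Fix $\eta$ so that the exponent is at most $T^{1/3}$, and then fix $J$.
These choices involve only constants that were available before Step~1.
Now \eqref{eq:capacity}, \eqref{eq:stopped} and \eqref{eq:unstopped} give
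$\Cp(\mathcal B_n)\leq\ee^{-cT^{1/3}}$, the desired contradiction.
\end{proof}

\section{The lower bound}\label{sec:lower}

We first show that a trajectory which nearly reaches its target can be
repaired cheaply.

\begin{lemma}\label{lem:repair}
Let $v$ be a regular Lipschitz control, and let $v_n\to v$ uniformly.
Consider trajectories on $[0,T]$, with $T=T_n\to\infty$, such that
\begin{enumerate}
\item $|\pi h_r-T\int_0^{r/T}v_n|\leq T^{2/5}$ for all $r$, and each
interval of length $\rho\geq T^{2/5}$ contains at most $C\rho$ jumps;
\item $|\delta_{1/T}h_T-\delta_{1/T}[x_n]|\leq\eta T^{-2/3}$.
\end{enumerate}
For large $n$, each of them has a repair of size
$(C\log T,\ C\eta T^{1/3})$, with $C$ independent of $\eta$.
\end{lemma}

\begin{proof}
Write $A_s=\Ad_{\gamma_v(s)}$. We claim that, for every $j\geq1$,
\begin{equation}\label{eq:span}
 \operatorname{span}_{s}A_sV_j=\nn_j,\qquad
 \operatorname{span}_{s}A_s[V_j,v(s)]=\nn_{j+1}.
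\end{equation}
For $j=1$, the first identity is the regularity of $v$. Assume the first
identity for some $j$, and let $\zeta\in\nn^*$ annihilate every
$A_s[V_j,v(s)]$. Then $\zeta\cdot A_sw=\zeta\cdot w$ for $w\in V_j$. If
$\pi_j$ is the projection onto $V_j$, it follows that $\zeta-\zeta\pi_j$
annihilates every $A_sV_j$. So it annihilates $\nn_j$, and $\zeta$
vanishes on $\nn_{j+1}$. This proves the second identity, which implies
the first one for $j+1$. Choose finitely many times $s_\alpha\in[0,1)$
that suffice for all the spans in \eqref{eq:span}, and put
$r_\alpha=\lfloor s_\alpha T\rfloor$.

To insert $w\in\Gamma$ at time $r$ means to insert a shortest word for
$\so_{i_r}^{-1}w\so_{i_r}$. This leaves the later labels unchanged and
multiplies $h_T$ on the left by $h_rwh_r^{-1}$. Let
$\sq:=\delta_{1/T}([x_n]h_T^{-1})$ denote the current discrepancy.
Initially $|\sq|\leq C\eta T^{-2/3}$. The insertions below have total
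length $O(T^{1/3})$. By (i), \eqref{eq:E1} and \eqref{eq:discrete}, two
properties therefore hold throughout. First, rescaled conjugation by
$h_{r_\alpha}$ is the linear map $A_{s_\alpha}+o(1)$. Second, if
$\rho\geq cT^{1/2}$ and $r_\alpha+\rho\leq T$, then
\begin{equation}\label{eq:increment}
 \delta_{1/T}\bigl(h_{r_\alpha}^{-1}h_{r_\alpha+\rho}\bigr)
 =\frac\rho T\bigl(v(s_\alpha)+O(\rho/T)+o(1)\bigr).
\end{equation}
For $z\in V_j$, cocompactness and \eqref{eq:box} provide
$w(z)\in\Gamma\cap\nn_j$ with $V_j$-component $z+O(1)$ and word length at
most $C(1+|z|)^{1/j}$. If this length is $o(T)$, then
\[
 \delta_{1/T}w(z)=T^{-j}\bigl(z+O(1)+o(|z|)\bigr).
\]
Starting with $j=1$ and $\sq\in\nn_1$, perform the following operations.

\emph{(a)} Suppose that $\sq\in\nn_j$ and $|\sq|\geq C_2T^{-j}$, where
$C_2$ is a large constant. By \eqref{eq:span}, write
$T^j\sq=\sum A_{s_\alpha}z_\alpha$ with $z_\alpha\in V_j$ and
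$|z_\alpha|\leq CT^j|\sq|$. Insert $w(z_\alpha)$ at time $r_\alpha$ for
each $\alpha$. The new discrepancy belongs to $\nn_j$, and its norm is at
most $CT^{-j}+o(|\sq|)\leq|\sq|/2$. Repeat until $|\sq|<C_2T^{-j}$.

\emph{(b)} The $V_j$-component of $[x_n]h_T^{-1}$ is now a bounded lattice
vector. Insert at time $0$ a bounded element of $\Gamma\cap\nn_j$ with
this component. Then $\sq\in\nn_{j+1}$ and $|\sq|\leq CT^{-j}$.

\emph{(c)} Suppose that $\sq\in\nn_{j+1}$ and
$T^{-j-1/2}\leq|\sq|\leq CT^{-j}$. For a small constant $\epsilon$, put
$\rho=\lceil\epsilon T^{j+1}|\sq|\rceil$, so that
$\epsilon T^{1/2}\leq\rho\leq C\epsilon T$. By \eqref{eq:span}, write
\[
 T^{j+1}\sq=\rho\sum_\alpha A_{s_\alpha}[z_\alpha,v(s_\alpha)],\qquad
 z_\alpha\in V_j,\quad|z_\alpha|\leq C/\epsilon.
\]
For each $\alpha$, insert $w=w(z_\alpha)$ at time $r_\alpha$ and $w^{-1}$
at time $r_\alpha+\rho$. This multiplies $h_T$ on the left by the
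conjugate under $h_{r_\alpha}$ of the group commutator of $w$ and
$h_{r_\alpha}^{-1}h_{r_\alpha+\rho}$. That element belongs to
$\Gamma\cap\nn_{j+1}$. By \eqref{eq:increment}, it equals
$\rho T^{-j-1}A_{s_\alpha}[z_\alpha,v(s_\alpha)]+O(\epsilon|\sq|)$ after
rescaling. For small $\epsilon$, the discrepancy is again halved. Repeat
until $|\sq|<T^{-j-1/2}$, and return to (a) with $j+1$ in place of $j$.

In the last layer, (b) gives $\sq=0$. Append a word for $\so_{i_T}^{-1}$
to end at $e$. There are $O(\log T)$ insertions in all. The lengths used
in (a) decrease geometrically. Their sum is at most $C\eta T^{1/3}$ for
$j=1$, and at most $CT^{1/(2j)}\leq CT^{1/4}$ for $j\geq2$. All other
words have bounded length.
\end{proof}

\begin{proposition}\label{prop:lower}
Assume \eqref{eq:target}. Let $v_n$ be optimal for $g_n$, and suppose that
$v_n\to v$ weakly. If $\tau>\Theta(v)$, then
$\cT_\theta(x_n)\leq T_n+o(T_n^{1/3})$.
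\end{proposition}

\begin{proof}
Use the notation of Lemmas~\ref{lem:structure} and~\ref{lem:stability},
with $\tilde p_n=0$.

\smallskip\noindent\emph{Step 1: the mean position of the path.}
Choose a continuous function $\tilde\kappa>0$ such that
$\tilde\cE:=\cE(\sigma,\tilde\kappa)$ satisfies
\begin{equation}\label{eq:tangent}
 \int_0^1\mu\Bigl(\frac{\tilde\cE}3+\frac{2\kappa\tilde\cE}{3\tilde\kappa}\Bigr)\dd s<\tau.
\end{equation}
This is possible by \eqref{eq:Theta2}: the function $\kappa+\epsilon$
satisfies \eqref{eq:tangent} for small $\epsilon$, and it can be
approximated in $L^1$ by uniformly bounded continuous functions
$\geq\epsilon$. Let $z(s)$ be the vector of Lemma~\ref{lem:brownian}(ii)
for the parameters $(\lambda(s),\tilde\kappa(s))$. Then
$\lambda\cdot z=-2\tilde\cE/(3\tilde\kappa)$. We claim that some
$w\in L^\infty([0,1];V)$ satisfies
\begin{equation}\label{eq:w}
 \lambda\cdot w\leq\lambda'\cdot z-\frac{\tilde\cE}3\ \text{ a.e.},\qquad
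 \dd E_v(w)=\int_0^1\Lambda_v'z-\tau\,\mathfrak d(g).
\end{equation}
Take a bounded $w$ with $\lambda\cdot w=\lambda'\cdot z-\tilde\cE/3-c$,
where $c$ is a constant. Since $p'=\mu(\lambda'-\kappa\lambda)$ and
$\xi\cdot\mathfrak d(g)=1$, the second condition in \eqref{eq:w} holds
after pairing with $\xi$ exactly when
\[
 c\int_0^1\mu=\tau-\int_0^1\mu\Bigl(\frac{\tilde\cE}3
 +\frac{2\kappa\tilde\cE}{3\tilde\kappa}\Bigr).
\]
By \eqref{eq:tangent}, this value of $c$ is positive. The remaining
discrepancy lies in $\ker\xi$. By \eqref{eq:corank}, it can be removed
without changing $\lambda\cdot w$. This proves the claim.

\smallskip\noindent\emph{Step 2: a conditioned walk.}
Fix a small $\eta>0$. The constants $C$ below are independent of $\eta$.
Let $\QQ,Y,M$ correspond to the tilt $\lambda_n$, and put
\[
 W(s):=T^{-1/3}Y_{sT}-\int_0^sw.
\]
Apply Lemma~\ref{lem:brownian}(ii) with the parameters at a point
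$s_0\in[0,1]$. The event there is open, so its probability is lower
semicontinuous in the starting point and in the covariance. Its paths are
also bounded. The conclusion, with the same event, therefore remains valid
for the parameters at nearby points $s$, after doubling $C$ and the
tolerance $\eta$ in the exponent. Divide $[0,1]$ into finitely many
intervals, each served by one such event. Tile the corresponding parts of
$[0,T]$ by blocks of length $(b+o(1))T^{2/3}$, where $b$ is the duration
of the event.

In each block, require $W$, reparametrized by $[0,b]$, to belong to this
event. Require also that $\omega_D\leq T^{1/4}$ for every subinterval $D$
of length at most $T^{2/5}$. By Lemma~\ref{lem:tilt}(ii), the second
requirement fails with probability $o(1)$. The primitive of $w$ varies by
$o(1)$ on a block. So, by Lemma~\ref{lem:tilt}(iii), a block that starts
at rescaled time $s$ with $|W|\leq\eta$ meets both requirements with
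conditional probability at least $\exp(-b(\tilde\cE(s)/3+3\eta))$. It then
ends with $|W|<\eta$. Define $\PP'$ by conditioning $\QQ$ on these
requirements, one block after another. Then
\begin{equation}\label{eq:cost}
 \log\frac{\dd\PP'}{\dd\QQ}\Big|_{\cF_{sT}}
 \leq T^{1/3}\Bigl(\int_0^s\frac{\tilde\cE}3+C\eta\Bigr).
\end{equation}
Under $\PP'$, $W$ is bounded independently of $n$, and
$\lambda_n\cdot W\leq C\eta$. The average of $W$ over each block is within
$C\eta$ of $z$. Approximating by continuous functions, we see that every
fixed $\varphi\in L^1$ satisfies
\begin{equation}\label{eq:average}
 \sup_s\Bigl|\int_0^s\varphi\,(W-z)\Bigr|\leq C\eta\norm\varphi_{L^1}+o(1).
\end{equation}

\smallskip\noindent\emph{Step 3: density and endpoint.}
Integrate by parts. Since $\lambda_n'\to\lambda'$ in $L^1$,
\eqref{eq:average} and \eqref{eq:w} give
\[
\begin{aligned}
 T^{-1/3}M_{sT}
 &=\int_0^s\lambda_n\cdot w+\lambda_n(s)\cdot W(s)-\int_0^s\lambda_n'\cdot W\\
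 &\leq\int_0^s(\lambda\cdot w-\lambda'\cdot z)+C\eta
 \leq-\int_0^s\frac{\tilde\cE}3+C\eta.
\end{aligned}
\]
Combine this with \eqref{eq:cost}, Lemma~\ref{lem:tilt}(i) and
$R_{v_n}\geq0$. We obtain \eqref{eq:density} with $A=C\eta T^{1/3}$.

Next apply Lemma~\ref{lem:linearization} with
$T^{2/5}/2\leq\ell\leq T^{2/5}$. Here $\cV=O(T^{17/20})$ and
$\norm Y_\infty=O(T^{1/3})$, so the error is $O(T^{-3/4})$. Since
$\Lambda_{v_n}\to\Lambda_v$ in $C^1$, \eqref{eq:average} and \eqref{eq:w}
give
\[
\begin{aligned}
 T^{2/3}\bigl(\delta_{1/T}h_T-g_n\bigr)
 &=\dd E_v(w)+\Lambda_v(1)W(1)-\int_0^1\Lambda_v'W+o(1)\\
 &=-\tau\,\mathfrak d(g)+O(\eta).
\end{aligned}
\]
By \eqref{eq:target},
$|\delta_{1/T}h_T-\delta_{1/T}[x_n]|\leq C\eta T^{-2/3}$. Hypothesis (i)
of Lemma~\ref{lem:repair} holds by construction. That lemma and
Lemma~\ref{lem:flow} give $\cT_\theta(x_n)\leq T+C\eta T^{1/3}$ for large
$n$. Let $\eta\to0$.
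\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
For \eqref{eq:ray}, take $g_n=g$ and $T_n=t_n+\tau t_n^{1/3}$. Then
\eqref{eq:target} holds. If $\tau<\Theta_-(g)$,
Proposition~\ref{prop:upper} gives $\cT_\theta(x_n)\geq T_n-C$. If
$\tau>\Theta_-(g)$, apply Proposition~\ref{prop:lower} with $v_n=v$ equal
to an optimal control that minimizes $\Theta$.

For \eqref{eq:cone}, take $g_n=\hat x_n$ and
$T_n=N(x_n)+\tau N(x_n)^{1/3}$. The first inequality follows from
Proposition~\ref{prop:upper}. For the second, choose optimal controls
$v_n$ for $g_n$. Every subsequence has a further subsequence converging
weakly to an optimal control $v$ for $g$, and $\Theta(v)\leq\Theta_+(g)$.
Apply Proposition~\ref{prop:lower}.
\end{proof}

\section{Directions with a cube-root delay}\label{sec:positive}

In this section $G$ is not virtually abelian. Thus $V_2\neq0$ and
$k\geq2$. We use the following theorem of Ax \cite[Theorem~3]{Ax}. Let
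$y_1,\ldots,y_k$ be germs of holomorphic functions of several variables,
linearly independent over $\mathbb Q$ modulo constants. Then
\begin{equation}\label{eq:ax}
 \operatorname{tr.deg}_\C\C(y_1,\ldots,y_k,\ee^{y_1},\ldots,\ee^{y_k})
 \geq k+\operatorname{rank}(\partial y).
\end{equation}

\begin{lemma}\label{lem:ax}
Let $B:V\to V^*$ be antisymmetric and nonzero. Then the function
$\lambda\mapsto\nabla F(\lambda)\cdot B\nabla H(\lambda)$ does not vanish
identically on $\cC$.
\end{lemma}

\begin{proof}
Choose coordinates with $\pi\Gamma=\Z^k$. The set $\cC$ is a connected
compact analytic hypersurface surrounding $0$. By analytic continuation,
no open part of it lies in an affine hyperplane. Regard
$\lambda_1,\ldots,\lambda_k$ as germs at a point of $\cC$, in a
complexified chart of $\cC$. By \eqref{eq:ax}, these germs and their
exponentials generate a field of transcendence degree at least $2k-1$.

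The function $H$ is a simple root of a monic polynomial whose coefficients
are Laurent polynomials in $\ee^{\lambda_1},\ldots,\ee^{\lambda_k}$. So the
field $\mathbb K:=\C(\ee^{\lambda_1},\ldots,\ee^{\lambda_k},H)$ of germs
on $\cC$ has transcendence degree at most $k$. By implicit differentiation,
it contains the restrictions of all partial derivatives of $H$. Put
$Q:=D^2H\,B\nabla H\in\mathbb K^k$. If the lemma fails, then
\[
 \lambda\cdot\nabla H=H,\qquad\lambda\cdot Q=0\qquad\text{on }\cC.
\]
Suppose that the germ $Q$ is nonzero. Since $H>0$, the vectors $\nabla H$
and $Q$ are then linearly independent over $\mathbb K$. The two equations
give
\[
 \operatorname{tr.deg}_\C\mathbb K(\lambda_1,\ldots,\lambda_k)\leq k+(k-2),
\]
a contradiction. Hence $Q=0$, and so $B\nabla H=0$, on all of $\cC$. But
$\nabla H(\cC)=\{L=0\}$ spans $V$. This contradicts $B\neq0$.
\end{proof}

Let $\sh(p):=m(p)H(p/m(p))$. This is the support function of $\{L\leq0\}$.
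It is analytic away from $0$, and $\nabla\sh(p)=\nabla H(p/m(p))$. For
$\zeta\in\nn^*$ with $\zeta|_V\neq0$, let $\gamma^\zeta$ be the horizontal
curve from $0$ with velocity
\begin{equation}\label{eq:geodesic}
 \sh(p^\zeta)\nabla\sh(p^\zeta),\qquad
 p^\zeta(s):=\zeta\Ad_{\gamma^\zeta(s)}|_V.
\end{equation}
By antisymmetry, as in \eqref{eq:skew}, $\sh(p^\zeta)$ is constant in $s$.
Hence $\gamma^\zeta(s)$ is defined for all $s\in\R$ and is analytic in
$(\zeta,s)$. The next lemma and its proof are those of Agrachev
\cite{Agrachev}, who built on \cite{RT}. We give the details because the
norm here is not Euclidean.

\begin{lemma}\label{lem:agrachev}
The map $\zeta\mapsto\gamma^\zeta(1)$ has a regular point.
\end{lemma}

\begin{proof}
Let $\norm\cdot$ be the norm on $V$ with unit ball $\{L\leq0\}$. The
gradients of $\frac12\norm\cdot^2$ and $\frac12\sh^2$ are inverse to each
other. The function $d(g):=\min\{\frac12\int\norm v^2:E(v)=g\}$ is
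continuous. Let $\mathcal D$ be the set of $g\neq0$ at which $d-\varphi$
has a local minimum for some smooth $\varphi$. It is dense, as one sees by
minimizing $d+|\cdot-g_0|^2/\epsilon$.

For $g\in\mathcal D$, every minimizing control is a critical point of
$\frac12\int\norm v^2-\varphi(E(v))$. It therefore solves
\eqref{eq:geodesic} with $\zeta=\dd\varphi_g\mathsf R_g$, and
$\sh(\zeta|_V)^2=2d(g)$. In particular, the minimizing control $v_g$ is
unique. Choose $g_0\in\mathcal D$ for which $\dd E_{v_{g_0}}$ has the
largest rank. As $g\to g_0$ in $\mathcal D$, uniqueness gives
$v_g\to v_{g_0}$ weakly in $L^2$. So the linear maps
$\zeta\mapsto\zeta\Ad_{\gamma_{v_g}}|_V\in L^2$ converge in norm, and their
rank is constant near $g_0$. Among the covectors that give the same
function $p^\zeta$, and hence the same curve, the one of least norm is
therefore bounded near $g_0$. Thus a dense subset of a neighborhood of
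$g_0$ lies in the image of a compact subset of $\{\zeta|_V\neq0\}$. The
whole neighborhood lies in that image, and Sard's theorem gives the
conclusion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}\textup{(ii)}]
Let $B$ be the antisymmetric map defined by
$Bv\cdot w=\zeta\cdot[v,w]$ for $v,w\in V$. With
$\lambda=\zeta|_V/m(\zeta|_V)$, the derivative of $m(p^\zeta(s))$ at $s=0$
is a positive multiple of $\nabla F(\lambda)\cdot B\nabla H(\lambda)$. By
Lemma~\ref{lem:ax}, after changing the sign of $\zeta|_{V_2}$ if
necessary, this derivative is negative on a nonempty open set of $\zeta$.
The function $\det\partial_\zeta\gamma^\zeta(s)$ is analytic on the
connected set $\{\zeta|_V\neq0\}\times\R$. By Lemma~\ref{lem:agrachev}, it
is nonzero at $(\zeta_0,1)$ for some $\zeta_0$ in this open set. It is
then nonzero at $(\zeta_0,\epsilon)$ for all small $\epsilon>0$.

For $\zeta$ near $\zeta_0$ and $s\in[0,1]$, define
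\[
 p(s):=p^\zeta(\epsilon s),\qquad\mu:=m(p),\qquad\lambda:=p/\mu,\qquad
 v:=\nabla H(\lambda),\qquad t:=\epsilon\,\sh(\zeta|_V).
\]
For small $\epsilon$ we have $\mu'<0$ on $[0,1]$. Also $L(v)=0$, so
$v\in\cA$, and $\gamma^\zeta(\epsilon s)=\delta_t\gamma_v(s)$. Since
$\Ad_{\delta_tg}|_V=t^{-1}\delta_t\Ad_g|_V$, we have $p=\xi\Lambda_v$ with
\[
 \xi:=t^{-1}\zeta\,\delta_t\,\mathsf R_{E(v)}^{-1}=\zeta\pi+O(\epsilon).
\]
The map $\pi E$ is linear. Hence \eqref{eq:E2} gives, for $w\in\cA$,
\[
 \xi\cdot(E(w)-E(v))\leq\int p\cdot(w-v)+C\epsilon\norm{w-v}_{L^1}^2.
\]
Convexity of $L$ and $D^2L>0$ give
$\lambda\cdot(w-v)\leq L(w)-c\min\{|w-v|^2,|w-v|\}$. Moreover,
$\int\mu L(w)\leq0$ because $\mu$ is positive and decreasing, and $\cA$ is
bounded in $L^1$. Therefore
\[
 \xi\cdot(E(w)-E(v))\leq-(c-C\epsilon)\norm{w-v}_{L^1}^2.
\]
Fix $\epsilon$ small. Then $v$ is the unique maximizer of $\xi\cdot E$ on
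$\cA$. So $g:=E(v)$ lies in $\partial K$, and $v$ is its only optimal
control.

Near $\zeta_0$, the map $\zeta\mapsto\gamma^\zeta(\epsilon)=E(tv)=\delta_tg$
is a local diffeomorphism. It follows that $v$ is regular and that the
directions $g$ fill an open set $U\subset\partial K$. Since $\mu'<0$, we
have $\Theta(v)>0$. By Lemma~\ref{lem:stability}, $\Theta(g):=\Theta(v)$
is continuous on $U$. The first line of \eqref{eq:dichotomy} now follows
from \eqref{eq:cone}, and the second from Proposition~\ref{prop:shape}.

It remains to prove that $N_{\lin}(g)<1$. Otherwise
$g\in\partial K_{\lin}$. By \eqref{eq:multiplier}, $v$ then maximizes
$\int\xi'\Lambda_vw$, for some $\xi'\neq0$, under the single convex
constraint $\int L(w)\leq0$. This constraint is strict at $w=0$, so
$\xi'\Lambda_v=c\lambda$ for a constant $c$. By Lemma~\ref{lem:structure},
$\xi'$ is a positive multiple of $\xi$. Then $\mu$ is constant, a
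contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heisenberg}]
Take $\Gamma=G$, so that $[x]=x^{-1}$ and
$H(\lambda)=2\cosh\lambda_1+2\cosh\lambda_2-4+a$. All directions are
regular. The function $Z(g):=g_1g_2-g_3$, in the coordinates of the
corollary, is homogeneous of degree two and satisfies $Z([x])=x_3$. Let
$c_1:=\max_KZ>0$. Let $\Theta_*$ be the minimum of $\Theta(v)$ over the
compact set of $v\in\cA$ with $Z(E(v))=c_1$.

We have $x_3=N(x)^2Z(\hat x)\leq c_1N(x)^2$. Consider points $x$ with
$u(t,x)\geq\theta$ and $x_3\geq(c_1-o(1))t^2$ as $t\to\infty$. By
Proposition~\ref{prop:shape}, their directions accumulate at maximizers of
$Z$. Then \eqref{eq:cone} gives $N(x)\leq t-(\Theta_*-o(1))t^{1/3}$.
Conversely, let $g$ be the endpoint of a control that attains $\Theta_*$.
Choose $[x]$ at bounded distance from $\delta_{t'}g$, where
$t'=t-(\Theta_*+\epsilon)t^{1/3}$. By \eqref{eq:ray} and
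Lemma~\ref{lem:amplification}, $u(t,x)\geq\theta$ for large $t$, and
$x_3=c_1t'^2+O(t)$. This proves the expansion with $c_2=2c_1\Theta_*$.

Suppose that $\Theta(v)=0$ for a maximizing control $v$, so that
$H(\lambda)$ is constant. If $y$ is the primitive of $v$, then
$Z(E(v))=\int y_2\,\dd y_1$. By Lemma~\ref{lem:structure}, $\lambda(s)$ is
proportional to the gradient $(y_2(s),\,y_1(1)-y_1(s))$ of this
functional. So $\lambda(0)$ lies on a coordinate axis. For $t\geq0$, the
function $t\sinh t$ is strictly convex in $\cosh t$, since its derivative
with respect to $\cosh t$ is $1+t\coth t$. On a level set of $H$, the
function $F=2\sum_i\lambda_i\sinh\lambda_i-H$ is therefore maximal exactly
on the axes. Admissibility gives $F(\lambda(0))\leq0$, while $R_v(1)=0$
gives $\int F(\lambda)=0$. So $F(\lambda)$ is constant, and $\lambda$
stays on one axis. Then $v$ is parallel to that axis and $Z(E(v))=0$,
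which is false. Hence $c_2>0$.
\end{proof}

\section{Other directions}\label{sec:remaining}

Three questions are not answered here. In a direction that is not regular,
we prove only the leading order, Proposition~\ref{prop:shape}. Regularity
enters both in the bound on the multipliers in Lemma~\ref{lem:stability}
and in the spanning property \eqref{eq:span}.

In a regular direction with $\Theta_-(g)=0$, formula \eqref{eq:ray} bounds
the correction by $o(t^{1/3})$ without identifying it. This case occurs
exactly when $H(\lambda)$ is constant along some optimal control. It
includes all directions of a virtually abelian group. On $\Z^d$,
Theorem~\ref{thm:dichotomy}(i) gives the logarithmic order in every
direction, but not the coefficient found on the axes in \cite{Hu}.

Finally, our estimates locate the level sets but do not describe the
profile of $u$ near them. Convergence to a traveling wave on a group that
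is not virtually abelian would require control of $u$ up to constant
factors, rather than factors $\exp(o(t^{1/3}))$.

\end{document}
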